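\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\av}{\operatorname{av}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title{Weakly Mixing Billiard Maps in Polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the billiard map, that is, the first return map to the boundary, is weakly mixing in every polygon with an angle that is not a rational multiple of $\pi$. For simply connected polygons this condition is also necessary. An eigenfunction of the map is an invariant section of a flat line bundle, and this bundle jumps whenever the direction becomes parallel to a side. Keeping the eigenvalue fixed and averaging over directions, we approximate the eigenfunction by sections whose renormalized Dirichlet energy decays polynomially. This allows us to follow it into an irrational corner, where it is ruled out by an argument about circle rotations.
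\end{abstract}

\maketitle

\section{Introduction}

A billiard table carries two classical dynamical systems: the flow, which follows the particle in time, and the map, which passes from one collision to the next \cite{CFS}, \cite{Tab}. One is ergodic exactly when the other is, but weak mixing does not pass from either to the other. This paper is about the map, when the table is a polygon. We call a vertex \emph{irrational} if its interior angle is not a rational multiple of $\pi$. Our main result is the following.

\begin{thm}\label{thm:map}
The billiard map of every polygon with an irrational vertex is weakly mixing.
\end{thm}

No convexity, genericity or Diophantine condition is assumed. In a simply connected polygon without irrational vertices, each trajectory takes finitely many directions, so the map is not ergodic. The theorem therefore determines exactly which simply connected polygons have a weakly mixing billiard map.

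By a polygon we mean a compact connected planar domain $P$ bounded by finitely many disjoint simple closed polygonal curves. Let $M$ be the set of inward unit vectors based on $\partial P$. The billiard map $T:M\to M$ follows a vector to the next side and reflects it there. It is defined almost everywhere and preserves the probability measure $\mu$ proportional to $\cos\vartheta\,ds\,d\vartheta$, where $s$ is arc length and $\vartheta$ is the angle with the normal. We write $L(\xi)$ for the side on which $\xi\in M$ is based.

Theorem \ref{thm:map} implies that all powers $T^k$, $k\geq 1$, are ergodic. It also implies that two independent particles, compared collision by collision, decorrelate: for measurable $B,B'\subset M$ and almost every $(\xi,\xi')$,
\[
\frac1N\,\#\{0\le n<N:\ T^n\xi\in B,\ T^n\xi'\in B'\}\longrightarrow \mu(B)\mu(B').
\]

Earlier work deals mostly with the flow. S.~Kerckhoff, H.~Masur and J.~Smillie \cite{KMS} proved ergodicity for a dense $G_\delta$ set of polygons, and Ya.~Vorobets \cite{Vor} gave an explicit sufficient condition. J.~Chaika and G.~Forni \cite{CF} proved that the flow is weakly mixing for a dense $G_\delta$ set of polygons. Two preprints of OpenAI \cite{OA1}, \cite{OA2} from 2026 prove that the flow is ergodic, and then weakly mixing, in every triangle with an irrational vertex. For rational polygons, F.~Arana-Herrera, J.~Chaika and G.~Forni \cite{ACF}, extending work of A.~Avila and V.~Delecroix \cite{AD}, determined when the flow is weakly mixing in almost every direction. The rational case shows how differently the two systems can behave: in almost every direction the parity of the number of collisions gives the map the eigenvalue $-1$, even when the flow is weakly mixing. For the map itself, the closest result is that of J.~Bobok and S.~Troubetzkoy \cite{BT}, who proved \emph{topological} weak mixing for generic polygons. We know of no earlier example of a polygon whose billiard map is weakly mixing with respect to $\mu$.

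The proof also treats the sides separately. Let $\mathcal L$ be the set of sides. For a trajectory, let $\mathbf N_n\in\Z^{\mathcal L}$ record how many of its first $n$ collisions occur on each side.

\begin{thm}\label{thm:counts}
Suppose that every side of $P$ ends at an irrational vertex. Then for every $k\ge2$ and almost every trajectory, the sequence $(\mathbf N_n)$ is equidistributed in $(\Z/k\Z)^{\mathcal L}$.
\end{thm}

The hypothesis holds for almost every polygon, and for every triangle with an irrational vertex. Both theorems follow from a statement about one functional equation. A choice of \emph{phases} assigns to each side $L$ a complex number $\zeta_L$ of modulus one.

\begin{thm}\label{thm:phases}
Let $P$ have an irrational vertex. Let $\varphi:M\to\mathbb C$ be measurable, not almost everywhere zero, and such that
\begin{equation}\label{eq:eigen}
\varphi(T\xi)=\zeta_{L(T\xi)}\,\varphi(\xi)\qquad\text{for almost every }\xi .
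\end{equation}
\begin{enumerate}
\item If $L$ ends at an irrational vertex, then $\zeta_L=\pm1$.
\item If all the phases are $\pm1$, then they all equal $1$ and $\varphi$ is constant.
\end{enumerate}
\end{thm}

Like Chaika and Forni \cite{CF}, we keep the eigenvalue fixed and let the direction vary. By Veech's criterion \cite{Ve84}, an eigenfunction forces a certain flat bundle to become almost trivial under renormalization. They rule this out by following all nearby directions at once through a sequence of scales, with a polynomially small loss at each. An irrational polygon does not unfold to a compact translation surface, so we measure triviality by a Dirichlet energy instead of a distance to the integer lattice.

The other ingredients with a history are these. The energy identity for angular Fourier modes goes back to V.~Guillemin and D.~Kazhdan \cite{GK}. On flat surfaces it was developed by Forni \cite{Fo97}, and by Forni and N.~Moll \cite{FM}. As we understand it, this identity, combined with a smoothing of the invariant function away from the vertices, is also the basis of \cite{OA1}, \cite{OA2}. Our proof of part (2) should be regarded as a version of that argument, and it is included because we need it for all polygons. The last step of the proof of part (1) is a classical argument for step cocycles over rotations (compare \cite{Ve69}, \cite{CK}). What is new is the treatment of non-real phases, for which the energy identity fails, and the passage to a vertex. The proofs below use none of the results just cited.

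\subsection{Organization of the paper}
Section \ref{subsec:open} lists some questions. Section \ref{sec:back} introduces sections and their energies, and ends with an outline of the proof. In Section \ref{sec:avg} we show that suitable averages over directions do not increase the energy. Section \ref{sec:prep} contains a form of Veech's criterion and an estimate near a vertex. The polynomial decay of the energy, Proposition \ref{prop:key}, is proved in Section \ref{sec:key}. We prove Theorem \ref{thm:phases} in Section \ref{sec:phases}, and deduce Theorems \ref{thm:map} and \ref{thm:counts} in Section \ref{sec:end}.

\subsection{Open questions}\label{subsec:open}

A polygon with holes may have no irrational vertex although the linear reflections in its sides generate an infinite group. A square with a tilted square obstacle is an example. Theorem \ref{thm:map} does not cover such tables.

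\begin{ques}
Is the billiard map of such a table weakly mixing?
\end{ques}

\begin{ques}
For which rational polygons are $\pm1$ the only eigenvalues of the billiard map in almost every direction?
\end{ques}

\begin{ques}
Is there a polygon whose billiard map is mixing?
\end{ques}

\section{Background}\label{sec:back}

We identify directions with $\T=\R/2\pi\Z$ and give $\T$ its Haar probability measure $d\theta$. For a function $g$ on $P\times\T$ we write $g(x)$ for $g(x,\cdot)$, and $\hat g_k(x)$ for its Fourier coefficients. The norms $\|\cdot\|_p$ and the inner product $\langle\cdot,\cdot\rangle$ always refer to the variable $\theta$. The average over a planar set $E$ is denoted by $\av_E$. Constants $C$, and the meaning of ``small'', depend only on $P$.

Let $R_L$ be the reflection in the line through the side $L$. It acts on points and on directions. Put $\sigma_L(\theta)=1$ if $\theta$ points out of $P$ across $L$, and $\sigma_L(\theta)=-1$ if it points into $P$. Fix a choice of phases.

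\begin{defin}
A \emph{section} is a bounded measurable function $g:P\times\T\to\mathbb C$ which is Lipschitz in $x$, uniformly for almost every $\theta$, and which satisfies, for almost every $\theta$,
\begin{equation}\label{eq:BC}
g(x,R_L\theta)=\zeta_L^{\sigma_L(\theta)}g(x,\theta)\qquad(L\in\mathcal L,\ x\in L).
\end{equation}
A \emph{plain section} is a section for the phases $\zeta_L\equiv1$.
\end{defin}

The product of a section and a plain section is a section. If $g$ is a section, then $|g|^2$ is a plain section.

Given a bounded solution $\varphi$ of \eqref{eq:eigen}, let $f(x,\theta)$ be the value of $\varphi$ at the last collision of the trajectory through $(x,\theta)$. We call $f$ an \emph{eigensection}. It is constant along free flights and satisfies \eqref{eq:BC} at collisions. It is only measurable, so in general it is not a section.

We will use unfolding. For almost every $\theta$, take one copy of $P$ for each direction in the orbit of $\theta$ under the group generated by the $R_L$. Glue the copies labelled $\theta'$ and $R_L\theta'$ along $L$, and remove the vertices. The result is a flat surface $\Sigma_\theta$ on which the labels define a parallel direction field. A function $g(\cdot,\theta)$ is continued across $L$ by the formula
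\begin{equation}\label{eq:unfold}
\tilde g(x)=\zeta_L^{-\sigma_L(\theta)}\,g(R_Lx,R_L\theta).
\end{equation}
Repeating this, we continue it to any simply connected region immersed in $\Sigma_\theta$. On such a region we use Euclidean coordinates $(t,y)$, with the $t$-axis along the direction field. The continuation of a section is locally Lipschitz. The continuation of an eigensection to a convex region is a function of $y$ alone.

The derivatives along and across the direction $\theta$ are
\[
X=\cos\theta\,\partial_1+\sin\theta\,\partial_2,\qquad Y=-\sin\theta\,\partial_1+\cos\theta\,\partial_2 .
\]
For $0<\beta\le1$ we define the \emph{energy at scale} $\beta$ by
\[
e_\beta(g)(x)=\beta^{-1}\|Xg(x)\|_2^2+\beta\|Yg(x)\|_2^2,\qquad D_\beta(g)=\int_Pe_\beta(g)\,dx .
\]
This is the Dirichlet energy for the metric $\beta\,dt^2+\beta^{-1}dy^2$, which is obtained from the unfolded surface by the Teichm\"uller flow for time $\frac12\log(1/\beta)$. If $|g|,|\chi|\le1$, then
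\begin{equation}\label{eq:leibniz}
D_\beta(\chi g)^{1/2}\le D_\beta(g)^{1/2}+D_\beta(\chi)^{1/2}.
\end{equation}

Put $\kappa(\beta)=(1-\beta)/(1+\beta)$. For $\beta<\beta'\le 1$, let $K_\beta$ and $Q_{\beta,\beta'}$ be the operators in the variable $\theta$ with Fourier multipliers
\[
\kappa(\beta)^{|k|/2}\qquad\text{and}\qquad\big(\kappa(\beta')/\kappa(\beta)\big)^{|k|/2},
\]
where $0^0=1$. Both are convolutions with Poisson kernels, and $K_{\beta'}=Q_{\beta,\beta'}K_\beta$. For $0<w\le1$, let $Q^w_{\beta,\beta'}$ be the convolution whose kernel is that of $Q_{\beta,\beta'}$ multiplied by $\max(1-|\theta|/w,0)$. For small $\beta$ the kernel of $Q_{\beta,2\beta}$ is at most $C\beta/(\beta^2+\theta^2)$ on $[-\pi,\pi]$. Hence
\begin{equation}\label{eq:trunc}
\|(Q_{\beta,2\beta}-Q^w_{\beta,2\beta})u\|_1\le C\,\frac\beta w\,\log\frac1\beta\;\|u\|_1 .
\end{equation}

\subsection{Outline of proof}
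An eigensection $f$ is a limit of sections $v_\beta$ with $D_\beta(v_\beta)\to0$ (Lemma \ref{lem:veech}). This comes with no rate. If the phases are $\pm1$, no rate is needed. In that case averaging over directions takes us from a fine scale to a coarse one without increasing the energy (Proposition \ref{prop:avg}), and it follows that $f$ does not depend on $x$.

For other phases the factor in \eqref{eq:BC} jumps when $\theta$ becomes parallel to $L$, and averaging destroys the boundary condition. The offending directions are dense once the table is unfolded, so we cannot stay away from them. Instead we pass from scale $\beta$ to scale $2\beta$ by a short-range average, after cutting the section off at collisions that are nearly grazing. The averaging inequality holds with constant exactly one, and the cutoff costs a power of $\beta$. So the costs can be summed over all scales, and $K_\beta f$ is close to a section of energy $O(\beta^{1/6})$.

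This rate is far better than the logarithmic cost of approaching a point in the plane. It lets us show that, at distance $\beta^{13}$ from a vertex, $f$ is close to a function $G(\theta)$ of modulus one which hardly changes under a shift by $\beta$. Winding around the vertex relates $G$ to its rotation by twice the vertex angle. If the angle is irrational, this relation forces $G$ to jump by a factor $\zeta_L^{\pm2}$ in a definite proportion of the intervals of length $\beta$.

\section{Averaging without raising the energy}\label{sec:avg}

We say that a section $g$ is \emph{$w$-clear} if $g(x,\theta)=0$ whenever $x$ lies on a side $L$ and $\theta$ is within $w$ of one of the two directions parallel to $L$.

\begin{prop}\label{prop:avg}
Let $0<\beta<\beta'\le1$ and let $g$ be a section.
\begin{enumerate}
\item If all the phases are $\pm1$, then $Q_{\beta,\beta'}g$ is a section and
\[D_{\beta'}(Q_{\beta,\beta'}g)\le D_\beta(g).\]
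\item For arbitrary phases, if $g$ is $w$-clear, then $Q^w_{\beta,\beta'}g$ is a section and
\[D_{\beta'}(Q^w_{\beta,\beta'}g)\le D_\beta(g).\]
\end{enumerate}
\end{prop}

The proposition comes from a pointwise inequality whose error term is a Jacobian. Write $Q=Q_{\beta,\beta'}$, let $m_k$ be its multiplier, and let $\Lambda$ be the operator with the bounded, real and odd multiplier
\[
\lambda_k=-2\sgn(k)(1-m_k^2).
\]
Let $\partial,\bar\partial=\frac12(\partial_1\mp i\partial_2)$. For an operator $B$ on $L^2(\T)$ put
\[
J_B(g)=\langle B\partial g,\partial g\rangle-\langle B\bar\partial g,\bar\partial g\rangle .
\]

\begin{lem}\label{lem:pointwise}
If $g:P\to L^2(\T)$ is Lipschitz, then almost everywhere on $P$
\[
e_{\beta'}(Qg)\le e_\beta(g)+J_\Lambda(g).
\]
\end{lem}

\begin{proof}
We have $X=e^{i\theta}\partial+e^{-i\theta}\bar\partial$ and $Y=i(e^{i\theta}\partial-e^{-i\theta}\bar\partial)$. By Parseval's identity,
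\[
e_\beta(g)=\sum_kE_\beta(\partial\hat g_{k-1},\bar\partial\hat g_{k+1}),\qquad E_\beta(a,b)=\beta^{-1}|a+b|^2+\beta|a-b|^2 .
\]
So it suffices to prove, for all $k\in\Z$ and $a,b\in\mathbb C$, that
\begin{equation}\label{eq:mode}
E_{\beta'}(m_{k-1}a,m_{k+1}b)-E_\beta(a,b)\le\lambda_{k-1}|a|^2-\lambda_{k+1}|b|^2 .
\end{equation}
Write $\kappa=\kappa(\beta)$, $\kappa'=\kappa(\beta')$ and $s=\kappa'/\kappa<1$. Expanding the square gives
\[
E_\beta(a,b)=\frac4{1-\kappa^2}|b+\kappa a|^2+2|a|^2-2|b|^2 .
\]
If $k\ge1$, then $m_{k+1}=sm_{k-1}$, so
\[
m_{k+1}b+\kappa'm_{k-1}a=m_{k+1}(b+\kappa a).
\]
Since $m_{k+1}^2/(1-\kappa'^2)\le1/(1-\kappa^2)$, the left side of \eqref{eq:mode} is at most $-2(1-m_{k-1}^2)|a|^2+2(1-m_{k+1}^2)|b|^2$. This is the right side. The case $k\le-1$ follows by exchanging $a$ and $b$, because $E_\beta$ is symmetric, $m_k$ is even and $\lambda_k$ is odd.

For $k=0$, inequality \eqref{eq:mode} reads
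\[
\Big(\frac s{\beta'}-\frac1\beta\Big)|a+b|^2+(s\beta'-\beta)|a-b|^2\le(1-s)\big(|a+b|^2+|a-b|^2\big).
\]
The first coefficient on the left is negative. The second is at most $1-s$, because $s(1+\beta')=(1+\beta)(1-\beta')/(1-\beta)\le1+\beta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:avg}]
For a Lipschitz function $u:P\to\mathbb C$, the Jacobian is $|\partial u|^2-|\bar\partial u|^2$, and by Green's formula its integral is $\frac12\operatorname{Im}\int_{\partial P}\bar u\,du$. Summing over Fourier modes, we get for every bounded real Fourier multiplier $B$
\begin{equation}\label{eq:green}
\int_PJ_B(g)\,dx=\frac12\operatorname{Im}\int_{\partial P}\langle B\dot g,g\rangle\,ds,
\end{equation}
where $\dot g$ is the derivative along the boundary. Fix a side $L$. Let $R$ be composition with $R_L$ in the variable $\theta$, and let $Z$ be multiplication by $\zeta_L^{\sigma_L}$. Both operators are unitary, and on $L$ we have $Rg=Zg$ and $R\dot g=Z\dot g$. If the multiplier of $B$ is odd, then $RB=-BR$. If in addition $BZ\dot g=ZB\dot g$, then on $L$
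\begin{equation}\label{eq:cancel}
\langle B\dot g,g\rangle=-\langle BR\dot g,Rg\rangle=-\langle ZB\dot g,Zg\rangle=-\langle B\dot g,g\rangle ,
\end{equation}
so this quantity vanishes.

In case (1), $Z$ is a scalar. Since $Q$ commutes with $R$, the function $Qg$ is a section. By \eqref{eq:green} and \eqref{eq:cancel}, $\int_PJ_\Lambda(g)=0$. Now integrate Lemma \ref{lem:pointwise} over $P$.

In case (2), write $Q^w=Q^w_{\beta,\beta'}$. Let $\psi_\phi$ be the indicator function of the arc of length $w$ centered at $\phi$, scaled so that $\int\psi_\phi(\theta)^2d\phi=1$. Then $\int\psi_\phi(\theta)\psi_\phi(\theta')\,d\phi=\max(1-|\theta-\theta'|/w,0)$. Hence
\[
Q^wg=\int\psi_\phi\,Q(\psi_\phi g)\,d\phi .
\]
Define in the same way $\Lambda^wg=\int\psi_\phi\Lambda(\psi_\phi g)\,d\phi$. This operator is bounded and self-adjoint, commutes with rotations, and anticommutes with reflections. So it is a real odd Fourier multiplier. Multiplication by $\psi_\phi$ commutes with derivatives in $x$. By the Cauchy--Schwarz inequality in $\phi$, followed by Lemma \ref{lem:pointwise},
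\[
e_{\beta'}(Q^wg)\le\int e_{\beta'}\big(Q(\psi_\phi g)\big)\,d\phi\le\int\big(e_\beta(\psi_\phi g)+J_\Lambda(\psi_\phi g)\big)d\phi=e_\beta(g)+J_{\Lambda^w}(g).
\]
The operators $Q^w$ and $\Lambda^w$ enlarge supports by at most $w$. For $x\in L$, the functions $g(x)$ and $\dot g(x)$ vanish within $w$ of the two discontinuities of $\sigma_L$. Therefore $Q^wZg=ZQ^wg$ and $\Lambda^wZ\dot g=Z\Lambda^w\dot g$ on $L$. The first identity shows that $Q^wg$ is a section. The second, with \eqref{eq:green} and \eqref{eq:cancel}, gives $\int_PJ_{\Lambda^w}(g)=0$.
\end{proof}

\section{Some preparatory results}\label{sec:prep}

\subsection{A form of Veech's criterion}
The next lemma says that the existence of an eigensection makes the bundle look trivial after a long renormalization.

\begin{lem}\label{lem:veech}
Let $f$ be an eigensection with $|f|\le1$. There are sections $v_\beta$ with $|v_\beta|\le1$ such that, as $\beta\to0$,
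\[
D_\beta(v_\beta)\to0\qquad\text{and}\qquad v_\beta\to f\ \text{ in }L^1(P\times\T).
\]
\end{lem}

\begin{proof}
Give each $\Sigma_\theta$ the flat metric $\beta\,dt^2+\beta^{-1}dy^2$. Let $d(x,\theta)$ be the distance to the vertices in this metric. Equivalently, it is the radius of the largest immersed flat disc centered at the point. It is $1$-Lipschitz in this metric, so $\beta^{-1}|Xd|^2+\beta|Yd|^2\le1$. We claim that, uniformly in $\beta$,
\begin{equation}\label{eq:volume}
\operatorname{Leb}\{(x,\theta):d(x,\theta)<\rho\}\le C\rho^2 .
\end{equation}
Indeed, such a point is the end of a straight segment in $\Sigma_\theta$ issuing from a vertex. Describe the segment by the vertex, its initial direction $\phi$ in $P$, its Euclidean length $\ell$, and the label $\theta_0$ of the copy of $P$ where it starts. These data satisfy
\[
\ell^2\big(\beta\cos^2(\phi-\theta_0)+\beta^{-1}\sin^2(\phi-\theta_0)\big)<\rho^2 .
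\]
Off a null set, the map $(\ell,\phi,\theta_0)\mapsto(x,\theta)$ locally takes $\ell\,d\ell\,d\phi\,d\theta_0$ to $dx\,d\theta$, since it consists of polar coordinates followed by reflections. For fixed $\phi$, the inequality describes an ellipse of area $\pi\rho^2$ in the polar coordinates $(\ell,\theta_0)$. Integrating over $\phi$ and summing over the vertices gives \eqref{eq:volume}.

Fix $0<\delta<1/2$. Let $\omega$ equal $0$ where $d\le\delta^2$, equal $1$ where $d\ge\delta$, and be an affine function of $\log d$ in between. It is a plain section. By \eqref{eq:volume} and a dyadic decomposition,
\[
D_\beta(\omega)\le\frac1{(\log\delta)^2}\int_{\{\delta^2<d<\delta\}}d^{-2}\le\frac C{|\log\delta|},\qquad\operatorname{Leb}\{\omega\ne1\}\le C\delta^2 .
\]

Put $h=\frac12\delta^2\sqrt\beta$. At a point with $d>\delta^2/2$, the segment in the $y$-direction of Euclidean length $2h$ centered at the point lies in an immersed flat disc. Let $F$ be the average of the continuation of $f$ over this segment. Then $|F|\le1$, and $F$ satisfies \eqref{eq:BC} where it is defined. In the disc the continuation is a function $\tilde f(y)$, so
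\[
XF=0,\qquad\beta|YF|^2=\delta^{-4}|\tilde f(y+h)-\tilde f(y-h)|^2 .
\]
Thus $v=\omega F$ is a section and $|v|\le1$.

Now let $\beta\to0$ with $\delta$ fixed. The points within Euclidean distance $h$ of $\partial P$ have measure $O(h)$. At all other points the values $\tilde f(y\pm h)$ are values of ordinary translates of $f(\cdot,\theta)$. By the continuity of translations in $L^2$, and dominated convergence in $\theta$, the integrals of $\beta|YF|^2$ and of $|F-f|$ over $\{d>\delta^2\}$ tend to zero. Hence
\[
\limsup_{\beta\to0}D_\beta(v)\le\frac C{|\log\delta|},\qquad\limsup_{\beta\to0}\|v-f\|_{L^1(P\times\T)}\le C\delta^2 .
\]
Letting $\delta$ tend to zero sufficiently slowly with $\beta$ completes the proof.
\end{proof}

\subsection{Sections near a vertex}\label{subsec:vertex}
Let $V$ be a vertex with interior angle $A$. Choose coordinates in which $V=0$ and $P$ coincides near $V$ with the sector $0\le\arg x\le A$. Let $\zeta_1$ be the phase of the side $\arg x=A$, and $\zeta_2$ that of the side $\arg x=0$. Extend these to a sequence $(\zeta_j)$ of period two. Put $\sigma(\theta)=\sgn\sin\theta$ and
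\[
Z_n(\theta)=\prod_{j=1}^n\zeta_j^{\sigma(\theta-jA)},\qquad S_r=\{x\in P:r<|x|<2r\}.
\]

\begin{lem}\label{lem:wedge}
Let $r$ be small, let $g$ be a section, and put $G=\av_{S_r}g(x)\in L^2(\T)$. Then
\begin{align}
\av_{S_r}\|g(x)-G\|_2^2&\le CD_r(g),\label{eq:wedge1}\\
\|G(\cdot-nA)-Z_nG\|_2&\le Cn\,D_r(g)^{1/2}\qquad(n>0\text{ even}).\label{eq:wedge2}
\end{align}
\end{lem}

\begin{proof}
Fix $\ell>0$ so that $P\cap\{|x|<2\ell\}$ is a circular sector, and assume $2r<\ell$. For almost every $\theta\in[0,2\pi)$, use \eqref{eq:unfold} repeatedly to continue $g(\cdot,\theta)$ around $V$. We obtain a function $\tilde g$ on the universal cover of the punctured disc of radius $2\ell$, where $\arg x$ ranges over $\R$. The sector $jA\le\arg x\le(j+1)A$ is a copy of the original one, and its label is the image of $\theta$ under an isometry of $\T$. Two applications of \eqref{eq:unfold} give
\begin{equation}\label{eq:twosheets}
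\tilde g(e^{2iA}x)=Z_2(\theta)^{-1}g(x,\theta-2A)\qquad(0\le\arg x\le A),
\end{equation}
where multiplication by $e^{2iA}$ means adding $2A$ to the argument.

For $-2\le m\le5$, let $\mathcal R_m$ be the rectangle given by
\[
\theta+m\pi<\arg x<\theta+(m+1)\pi,\qquad|t|<\ell,\qquad|y|<2r,
\]
where $x=e^{i\theta}(t+iy)$. Up to a null set, these rectangles cover the region $\Omega=\{|x|<2r,\ 0<\arg x<3A\}$. Put
\[
\mathcal E(\theta)=\sum_m\int_{\mathcal R_m}\big(r^{-1}|\partial_t\tilde g|^2+r|\partial_y\tilde g|^2\big)\,dt\,dy .
\]
The rectangles meet a bounded number of sectors, so $\int\mathcal E\,d\theta\le CD_r(g)$.

The substitution $|y|=r\eta$ turns $\mathcal R_m$ into the fixed rectangle $(-\ell,\ell)\times(0,2)$, and its term in $\mathcal E$ into the ordinary Dirichlet integral. Let $c_m$ be the mean of $\tilde g$ on $\mathcal R_m$. By the Poincar\'e and trace inequalities on the fixed rectangle, the integral of $|\tilde g-c_m|^2$ is at most $C\mathcal E(\theta)$ on the side $\eta=0$, and on each segment $t=\mathrm{const}$. Consecutive rectangles share half of the side $\eta=0$. Hence $|c_m-c_{m+1}|^2\le C\mathcal E(\theta)$. Integrating the bound on the segments over $|t|<2r$, we obtain
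\[
r^{-2}\int_\Omega|\tilde g-c_0|^2\,dt\,dy\le C\mathcal E(\theta).
\]
The region $\Omega$ contains $S_r$ and $e^{2iA}S_r$, each of area $\frac32Ar^2$. Integration in $\theta$ now gives \eqref{eq:wedge1}. By \eqref{eq:twosheets}, the means of $\tilde g$ on these two sets are $G(\theta)$ and $Z_2(\theta)^{-1}G(\theta-2A)$. Both are within $C\mathcal E(\theta)^{1/2}$ of $c_0$, which gives \eqref{eq:wedge2} for $n=2$. The general case follows from the triangle inequality and the identity $Z_{n+2}(\theta)=Z_n(\theta)Z_2(\theta-nA)$ for even $n$.
\end{proof}

\section{The key proposition}\label{sec:key}

Lemma \ref{lem:veech} gives sections of small energy with no rate. We now show that a polynomial rate follows automatically, provided that the sections are only required to approximate $K_\beta f$. Let $P(\beta)$ be the set of points of $P$ at distance at least $\exp(-\frac12\beta^{-1/6})$ from every vertex.

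\begin{prop}\label{prop:key}
Let $f$ be an eigensection with $|f|\le1$, for any choice of phases. For every small $\beta$ and every $\delta>0$, there are a section $g$ with $|g|\le1$, and a function $\epsilon\ge0$ on $P$ with $\int_P\epsilon\le\delta$, such that
\begin{enumerate}
\item $D_\beta(g)\le C\beta^{1/6}$;
\item $\|g(x)-K_\beta f(x)\|_1\le C\beta^{1/6}+\epsilon(x)$ for almost every $x\in P(\beta)$.
\end{enumerate}
\end{prop}

The proposition is obtained by iterating Proposition \ref{prop:avg} with the following cutoffs, which we construct afterwards.

\begin{lem}\label{lem:cutoff}
For small $\beta$ and $w=\beta^{2/3}$, there is a $w$-clear plain section $\chi_\beta$ with $0\le\chi_\beta\le1$ such that
\[
D_\beta(\chi_\beta)\le C\beta^{1/6},\qquad\|1-\chi_\beta(x)\|_1\le Cw\quad\text{for }x\in P(\beta).
\]
\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:key} assuming Lemma \ref{lem:cutoff}]
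Put $\beta_j=2^{-j}\beta$ and $w_j=\beta_j^{2/3}$. By Lemma \ref{lem:veech}, and since $K_{\beta_N}f\to f$ in $L^1$, we can choose $N$ so large that $g^{(N)}=v_{\beta_N}$ satisfies $D_{\beta_N}(g^{(N)})\le\beta^{1/6}$, and so that the function
\[
\epsilon(x)=\|g^{(N)}(x)-K_{\beta_N}f(x)\|_1
\]
has integral at most $\delta$. For $j=N,\dots,1$ define
\[
g^{(j-1)}=Q^{w_j}_{\beta_j,\beta_{j-1}}\big(\chi_{\beta_j}g^{(j)}\big).
\]
The kernels are positive and have mass at most one, so $|g^{(j)}|\le1$ for all $j$. Each product $\chi_{\beta_j}g^{(j)}$ is $w_j$-clear. By Proposition \ref{prop:avg}(2) and \eqref{eq:leibniz}, $g^{(j-1)}$ is a section and
\[
D_{\beta_{j-1}}(g^{(j-1)})^{1/2}\le D_{\beta_j}(g^{(j)})^{1/2}+C\beta_j^{1/12}.
\]
Summing the geometric series gives (1) for $g=g^{(0)}$.

Let $x\in P(\beta)$, so that $x\in P(\beta_j)$ for all $j$. Recall that $Q_{\beta_j,\beta_{j-1}}$ is a contraction of $L^1(\T)$ which takes $K_{\beta_j}f$ to $K_{\beta_{j-1}}f$. By \eqref{eq:trunc} and Lemma \ref{lem:cutoff},
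\begin{multline*}
\|g^{(j-1)}(x)-K_{\beta_{j-1}}f(x)\|_1\\
\le\|g^{(j)}(x)-K_{\beta_j}f(x)\|_1+Cw_j+C\beta_j^{1/3}\log(1/\beta_j).
\end{multline*}
The last two terms are at most $C\beta_j^{1/6}$, and summing over $j$ gives (2).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cutoff}]
Put $\tau=\beta^{-1/6}$. We first cut off the vertices. For a vertex $V$, write $x-V=e^{i\theta}(t+iy)$ and $\rho^2=\beta t^2+\beta^{-1}y^2$. Let $\chi_V$ equal $0$ where $\rho\le e^{-2\tau}$, equal $1$ where $\rho\ge e^{-\tau}$, and be an affine function of $\log\rho$ in between. We have $\sqrt\beta\,|x-V|\le\rho\le|x-V|/\sqrt\beta$. So for small $\beta$,
\[
\chi_V=0\ \text{ if }|x-V|\le e^{-3\tau},\qquad\chi_V=1\ \text{ if }|x-V|\ge e^{-\tau/2}.
\]
If $x$ lies on a side $L$ ending at $V$, then replacing $\theta$ by $R_L\theta$ does not change $\rho$. On all other sides $\chi_V=1$. Thus $\chi_V$ is a plain section. In the area-preserving coordinates $(\sqrt\beta\,t,y/\sqrt\beta)$ it is the usual logarithmic cutoff, so $D_\beta(\chi_V)\le2\pi/\tau$.

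Next we cut off the grazing collisions. For a side $L$, let $s\in[0,|L|]$ be the coordinate along $L$, let $h$ be the height above $L$ measured into $P$, and put $m(s)=\min(s,|L|-s)$. For small $w$, the triangle $\Delta_L=\{0\le h\le w\,m(s)\}$ lies in $P$ and meets $\partial P$ only in $L$. Let $W_L$ be the set of directions within $w$ of a direction parallel to $L$. Away from the vertices define
\[
\chi_L(x,\theta)=\frac h{w\,m(s)}\quad\text{on }\Delta_L\times W_L,\qquad\chi_L=1\quad\text{elsewhere}.
\]
This function is locally Lipschitz in $x$ away from the vertices. It vanishes on $L\times W_L$, and it satisfies \eqref{eq:BC} with trivial phases because $W_L$ is invariant under $R_L$. On $\Delta_L\times W_L$ we have $|\partial_s\chi_L|\le1/m$ and $|\partial_h\chi_L|=1/(wm)$, and therefore
\[
|X\chi_L|\le\frac2m,\qquad|Y\chi_L|\le\frac2{wm}.
\]
At points of $\Delta_L$ where no $\chi_V$ vanishes, $m(s)\ge\frac12e^{-3\tau}$. The set $W_L$ has measure at most $Cw$. So the energy of $\chi_L$ on the set where no $\chi_V$ vanishes is at most
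\[
Cw\int_{\{m\ge e^{-3\tau}/2\}}wm\Big(\frac1{\beta m^2}+\frac\beta{w^2m^2}\Big)ds\le C\,\frac{w^2\tau}\beta=C\beta^{1/6}.
\]

Let $\chi_\beta$ be the product of all the $\chi_V$ and all the $\chi_L$. It vanishes near the vertices, so it is Lipschitz in $x$ uniformly in $\theta$, and it is a $w$-clear plain section. The product rule and the two energy bounds give $D_\beta(\chi_\beta)\le C\beta^{1/6}$. Finally, if $x\in P(\beta)$, then $\chi_\beta(x,\theta)=1$ unless $\theta\in\bigcup_LW_L$.
\end{proof}

\section{Proof of Theorem \ref{thm:phases}}\label{sec:phases}

Replacing $\varphi$ by $\varphi/(1+|\varphi|)$, we may assume that $|\varphi|\le1$. Let $f$ be the corresponding eigensection.

\subsection{Real phases}
\begin{proof}[Proof of Theorem \ref{thm:phases}(2)]
Let $v_\beta$ be as in Lemma \ref{lem:veech}. By Proposition \ref{prop:avg}(1),
\[
D_{1/2}(Q_{\beta,1/2}v_\beta)\le D_\beta(v_\beta)\to0 .
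\]
The $k$-th multiplier of $Q_{\beta,1/2}$ is at least $3^{-|k|/2}$. So the gradient of the $k$-th Fourier coefficient of $v_\beta$ tends to zero in $L^2(P)$. That coefficient converges to $\hat f_k$, which is therefore constant. Hence $f(x,\theta)=F(\theta)$ almost everywhere, and also $\varphi(x,\theta)=F(\theta)$ almost everywhere on $M$.

Equation \eqref{eq:eigen} now says that $F\circ R_L=\zeta_LF$ for every side $L$. The reflections in the two sides at an irrational vertex of angle $A$ compose to the rotation by $2A$, so $F(\theta+2A)=\pm F(\theta)$ with a fixed sign. Since $e^{2ikA}\ne\pm1$ for $k\ne0$, the function $F$ is constant. It is not zero, so every $\zeta_L$ equals $1$.
\end{proof}

In particular $T$ is ergodic. For arbitrary phases $|\varphi|$ is invariant, hence constant. From now on we normalize $\varphi$ so that $|f|=1$.

\subsection{Following the eigensection into a vertex}
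A measurable function changes little, on average over $P$, under a small shift of $\theta$. The next lemma shows that for an eigensection this remains true extremely close to a vertex. We use the notation of Section \ref{subsec:vertex}.

\begin{lem}\label{lem:corner}
Put $r=\beta^{13}$. As $\beta\to0$,
\[
\av_{S_r}\Big(\|f(x,\cdot+\beta)-f(x)\|_2^2+\|K_rf(x)-f(x)\|_2^2\Big)\to0 .
\]
\end{lem}

\begin{proof}
Let $g$ be given by Proposition \ref{prop:key} at scale $\beta$, with $\delta=\beta r^2$. Put $H(x)=\|g(x)\|_2^2$. The function $|g|^2$ is a plain section, and $Q_{\beta,1}|g|^2=H$. By Proposition \ref{prop:avg}(1), applied with trivial phases,
\[
\int_P|\nabla H|^2=D_1(H)\le D_\beta(|g|^2)\le4D_\beta(g)\le C\beta^{1/6}.
\]
The Poincar\'e inequality in the plane is invariant under scaling. So for small $\rho$ the averages of $H$ on $S_\rho$ and $S_{2\rho}$ differ by at most $C\|\nabla H\|_{L^2(P)}$. Apply this $O(\log(1/r))$ times, and then apply the Poincar\'e inequality on $P$. We obtain
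\[
|\av_{S_r}H-\av_PH|\le C\beta^{1/12}\log(1/r)\to0 .
\]

Next, $\big|H(x)-\|K_\beta f(x)\|_2^2\big|\le2\|g(x)-K_\beta f(x)\|_1$. For small $\beta$ we have $S_r\subset P(\beta)$, and the area of $P\setminus P(\beta)$ tends to zero. By Proposition \ref{prop:key}(2) and the choice of $\delta$, the average of this difference tends to zero both on $S_r$ and on $P$. Since $\av_P\|K_\beta f\|_2^2\to1$, it follows that $\av_{S_r}\|K_\beta f\|_2^2\to1$. As $|f|=1$, this means that
\[
\av_{S_r}\sum_k\big(1-\kappa(\beta)^{|k|}\big)|\hat f_k(x)|^2\to0 .
\]
The lemma follows from Parseval's identity and the inequalities
\[
|e^{ik\beta}-1|^2\le C\big(1-\kappa(\beta)^{|k|}\big),\qquad\big(1-\kappa(r)^{|k|/2}\big)^2\le1-\kappa(\beta)^{|k|}.
\]
The first holds because $\kappa(\beta)\le e^{-2\beta}$, and the second because $\kappa(\beta)\le\kappa(r)\le1$.
\end{proof}

\subsection{The obstruction at an irrational vertex}
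\begin{proof}[Proof of Theorem \ref{thm:phases}(1)]
Let $V$ be an irrational vertex, of angle $A$. Let $q\to\infty$ through the denominators of the continued fraction convergents of $A/\pi$. Put
\[
\beta=\frac\pi{2q},\qquad r=\beta^{13},
\]
and let $n$ be the largest even integer not exceeding $q$.

Apply Proposition \ref{prop:key} at scale $r$, with $\delta=r^3$. We get a section $g$ with $D_r(g)\le Cr^{1/6}$. Since $S_r\subset P(r)$ for small $r$, we also get $\av_{S_r}\|g(x)-K_rf(x)\|_1\to0$. Let $G=\av_{S_r}g(x)$. All the functions involved are bounded by one, so Lemma \ref{lem:corner} and \eqref{eq:wedge1} give $\av_{S_r}\|f(x)-G\|_2^2\to0$. Using $|f|=1$ and Lemma \ref{lem:corner} once more, we conclude that
\begin{equation}\label{eq:G}
\big\||G|-1\big\|_2\to0,\qquad\|G(\cdot+\beta)-G\|_2\to0 .
\end{equation}
By \eqref{eq:wedge2},
\[
\|G(\cdot-nA)-Z_nG\|_2\le Cq\,r^{1/12}\le Cq^{-1/12}\to0 .
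\]
Thus $Z_nG$ is close to a rotation of $G$, and so it also changes little under the shift by $\beta$. Together with \eqref{eq:G}, this gives
\begin{equation}\label{eq:Z}
\|Z_n(\cdot+\beta)-Z_n\|_2\to0 .
\end{equation}

We now compute the left side of \eqref{eq:Z}. The function $Z_n$ is locally constant away from the $2n$ points $jA$ and $jA+\pi$, $1\le j\le n$. At each of these points it is multiplied by $\zeta_j^{\pm2}$. By the best approximation property of convergents, the distance from $jA/\pi$ to the nearest integer exceeds $1/(2q)$ for $0<j<q$. So the $2n$ points are more than $\beta$ apart, and an interval $(\theta,\theta+\beta)$ contains at most one of them. For $i=1,2$, the set of $\theta$ for which it contains such a point with $j\equiv i\pmod2$ has measure $n\beta/2\pi=n/(4q)$. This is at least $1/6$ once $q\ge3$. Therefore
\[
\|Z_n(\cdot+\beta)-Z_n\|_2^2\ge\frac16\big(|\zeta_1^2-1|^2+|\zeta_2^2-1|^2\big).
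\]
By \eqref{eq:Z}, $\zeta_1^2=\zeta_2^2=1$.
\end{proof}

\section{Proof of Theorems \ref{thm:map} and \ref{thm:counts}}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:map}]
Let $\varphi\in L^2(M)$ be a non-zero function with $\varphi\circ T=\zeta\varphi$. Then $|\zeta|=1$, and $\varphi$ satisfies \eqref{eq:eigen} with every phase equal to $\zeta$. Theorem \ref{thm:phases}(1) gives $\zeta=\pm1$. Then Theorem \ref{thm:phases}(2) shows that $\varphi$ is constant. So $T$ has no non-constant eigenfunction, that is, $T$ is weakly mixing.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:counts}]
Let $\Gamma=(\Z/k\Z)^{\mathcal L}$, with standard generators $\mathbf 1_L$, and consider the extension
\[
\hat T(\xi,a)=\big(T\xi,\ a+\mathbf 1_{L(T\xi)}\big)
\]
of $T$ to $M\times\Gamma$. Expand an invariant $L^2$ function in characters of $\Gamma$, as $\sum_c\varphi_c(\xi)c(a)$. Each $\varphi_c$ satisfies \eqref{eq:eigen} with the phases $\zeta_L=\overline{c(\mathbf 1_L)}$. Suppose that $\varphi_c\ne0$. Every side ends at an irrational vertex, so by Theorem \ref{thm:phases}(1) all these phases are $\pm1$. By Theorem \ref{thm:phases}(2), $c$ is trivial and $\varphi_c$ is constant. Hence $\hat T$ is ergodic. The second coordinate of $\hat T^n(\xi,0)$ is $\mathbf N_n$ modulo $k$, and $M\times\{0\}$ has positive measure. The theorem now follows from Birkhoff's ergodic theorem.
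\end{proof}

\end{document}
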